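\documentclass[11pt]{article}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand{\GG}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\PP}{{\cal P}}
\newcommand{\FF}{\mathbf{F}_2}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mw}{mw}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Sublinear cuts, layerings and polynomial merge-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $n$-vertex graphs of a hereditary class have rank-width (equivalently, clique-width)
$O(n^\delta)$ for some $\delta<1$ if and only if the radius-$r$ merge-width of the class is bounded by a polynomial in $r$.
This is the counterpart for dense graphs of the theorem of Dvo\v{r}\'ak and Norin on strongly sublinear separators and polynomial
expansion. Moreover, rank-width $O(n/\log^{30}n)$ already forces subexponential merge-width.
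In particular, all these classes are $\chi$-bounded and have linear neighborhood complexity.
\end{abstract}

In sparse graphs, the global property of having small separators is equivalent to a local one, the absence of dense shallow minors.
In this paper we prove such an equivalence for all hereditary graph classes, however dense they are.
We start by recalling the sparse case.

A \emph{balanced separator} of an $n$-vertex graph is a set of vertices whose complement splits into two parts of size at most $2n/3$
with no edges between them. A class $\GG$ has \emph{sublinear separators} if its $n$-vertex graphs have balanced separators of size $o(n)$,
and \emph{strongly sublinear separators} if the size is $O(n^\delta)$ for some $\delta<1$. Planar graphs are the classical example~\cite{lt}.
Let $\nabla_r(\GG)$ be the supremum of $|E(H)|/|V(H)|$ over the minors $H$ of graphs in $\GG$ whose branch sets have radius at most $r$.
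The class has \emph{bounded}, \emph{subexponential} or \emph{polynomial expansion} if $\nabla_r(\GG)$ is finite for all $r$, is $2^{o(r)}$,
or is bounded by a polynomial in $r$, respectively.

Using an argument of Plotkin, Rao and Smith~\cite{prs}, Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{grad2} showed that subexponential expansion
gives sublinear separators. Dvo\v{r}\'ak~\cite{dvorak} proved a converse for subgraph-closed classes of bounded maximum degree with strongly
sublinear separators, and conjectured that the degree bound can be dropped. This was confirmed in the following strong form;
see~\cite{er,dnote} for the quantitative aspects.

\begin{theorem}[Dvo\v{r}\'ak and Norin~\cite{dn}]\label{thm-dn}
A subgraph-closed class has strongly sublinear separators if and only if it has polynomial expansion.
\end{theorem}

Both sides of Theorem~\ref{thm-dn} have established analogues for dense graphs. In place of subgraph-closed classes, one considers
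\emph{hereditary} classes, those closed under induced subgraphs.

The size of a separator is replaced by the rank of a cut. Let $G$ be a graph with vertex set $V$ and adjacency matrix $M$,
taken over the two-element field $\FF$. For $A,B\subseteq V$, let $\rk(A,B)$ be the rank of the submatrix $M[A,B]$.
A \emph{cut} is a pair $(A,V\setminus A)$. Its \emph{rank} is $\rk(A,V\setminus A)$, and it is \emph{balanced} if both sides have size at most $2|V|/3$.
Let $\rho_\GG(n)$ be the least integer such that each graph in $\GG$ with at least $2$ and at most $n$ vertices has a balanced cut of rank at most $\rho_\GG(n)$.
We say that $\GG$ has \emph{sublinear cuts} if $\rho_\GG(n)=o(n)$, and \emph{strongly sublinear cuts} if $\rho_\GG(n)=O(n^\delta)$ for some $\delta<1$.

A \emph{decomposition} of $G$ is a rooted binary tree of subsets of $V$ whose root is $V$, whose leaves are the singletons, and in which every other
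node is partitioned by its two sons. The \emph{rank-width}~\cite{os} of $G$ is the least $k$ such that $G$ has a decomposition with
$\rk(X,V\setminus X)\le k$ for all nodes $X$. Its relation to balanced cuts was recently studied by Anand~\cite{anand}.
Classes with strongly sublinear separators and classes of bounded rank-width have strongly sublinear cuts. Among hereditary classes, the property is preserved
by complementation and by closing the class under substitution of graphs for vertices.

Expansion is replaced by merge-width, which was introduced by Dreier and Toru\'nczyk~\cite{dt}.
A \emph{merge sequence} of $G$ is a sequence $(\PP_1,R_1),\ldots,(\PP_m,R_m)$ such that
\begin{itemize}
\item $\PP_1,\ldots,\PP_m$ are partitions of $V$, each refining the next one, $\PP_1$ consists of singletons, and $\PP_m=\{V\}$;
\item $R_1\subseteq\ldots\subseteq R_m$ are sets of pairs of vertices; and
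\item for all $t$ and all $A,B\in\PP_t$ (possibly equal), the pairs between $A$ and $B$ that are not in $R_t$ are either all edges or all non-edges of $G$.
\end{itemize}
Its \emph{radius-$r$ width} is the maximum, over $t\ge2$, of the number of parts of $\PP_{t-1}$ met by a ball of radius $r$ in the graph $(V,R_t)$.
Let $\mw_r(G)$ be the minimum radius-$r$ width of a merge sequence of $G$, and let $\mw_r(\GG)$ be its supremum over $G\in\GG$.
We define \emph{bounded}, \emph{subexponential} and \emph{polynomial merge-width} in the same way as for expansion.
Bounded merge-width generalizes both bounded expansion and bounded twin-width, and it coincides with bounded expansion for classes that exclude a biclique as a subgraph~\cite{dt}.

Our main result is the following.

\begin{theorem}\label{thm-main}
For every hereditary class $\GG$, the following claims are equivalent.
\begin{itemize}
\item[\rm(a)] $\GG$ has strongly sublinear cuts.
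\item[\rm(b)] For some $\delta<1$, the $n$-vertex graphs in $\GG$ have rank-width $O(n^\delta)$.
\item[\rm(c)] For some $\delta<1$, the $n$-vertex graphs in $\GG$ have clique-width $O(n^\delta)$.
\item[\rm(d)] $\GG$ has polynomial merge-width.
\item[\rm(e)] There is a polynomial $f$ such that every graph in $\GG$ has a single merge sequence whose radius-$r$ width is at most $f(r)$ for all $r\ge 1$.
\end{itemize}
\end{theorem}

We also obtain dense versions of the two results on subexponential expansion. Here it suffices that the cuts are smaller than linear by a polylogarithmic factor.

\begin{theorem}\label{thm-subexp}
Let $\GG$ be a hereditary class. If $\rho_\GG(n)=O(n/\log^{30}n)$, then $\mw_r(\GG)=2^{O(\sqrt r)}$.
Conversely, if $\GG$ has subexponential merge-width, then it has sublinear cuts.
\end{theorem}

We made no attempt to optimize the exponent $30$. The converse fails for exponential merge-width: subcubic graphs have merge-width $O(3^r)$~\cite{dt},
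and balanced cuts of cubic expanders have linear rank.

By these theorems, one hypothesis on cuts yields the whole theory of bounded merge-width.
Every hereditary class with $\rho_\GG(n)=O(n/\log^{30}n)$ is $\chi$-bounded and has linear neighborhood complexity and the strong Erd\H{o}s--Hajnal property,
by the results of Bonamy and Geniet~\cite{bg}. For $\chi$-boundedness, this extends the theorem of Dvo\v{r}\'ak and Kr\'al'~\cite{dk} from constant to almost linear rank-width.
All first-order transductions of such a class have bounded merge-width~\cite{dt}, and first-order model checking on it is fixed-parameter tractable~\cite{dt,dmt}.
Among sparse classes, Theorem~\ref{thm-main} describes exactly the classes of Theorem~\ref{thm-dn}.

\begin{corollary}\label{cor-sparse}
A hereditary class has polynomial expansion if and only if it has polynomial merge-width and excludes some biclique $K_{t,t}$ as a subgraph.
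\end{corollary}

For classes with strongly sublinear separators, bounded merge-width follows from~\cite{dn} and~\cite{dt}.
For dense classes, the closest earlier result we know is that of Dreier, M\"ahlmann, Pilipczuk and Toru\'nczyk~\cite{dmpt}, by which the $n$-vertex graphs of a monadically dependent class have
radius-$r$ merge-width $n^{o(1)}$ for each fixed $r$. Their construction runs in polynomial time. Ours is not efficient, but it gives bounds independent of $n$.

The proof of Theorem~\ref{thm-dn} finds a subdivided expander inside a dense shallow minor. In a hereditary class we may not delete edges, and we have no
such obstruction to start from. We therefore build the merge sequence directly, from the following objects.
A \emph{layering of height $h$} is a function $p:V\to\{0,\ldots,h\}$. Its \emph{ends} are the sets $p^{-1}(0)$ and $p^{-1}(h)$.
Writing $\{p<i\}$ for $\{v\in V:p(v)<i\}$ and so on, the \emph{order} of $p$ is
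$$\max_{i\in\mathbf{Z}}\ \rk(\{p<i\},\{p>i\}).$$
For example, the distance from a set of vertices, truncated at $h$, is a layering of order $0$.
We say that $G$ is \emph{$(h,k)$-separable} if for every $T\subseteq V$ with $|T|>k$, there is a layering $p$ of height $h$ and order at most $k$ such that
$$|T\cap p^{-1}(0)|\cdot|T\cap p^{-1}(h)|\ge |T|^{3/2}/k.$$
This is a relative of the flip-separability of Bonnet et al.~\cite{sep}. The first half of the proof turns cuts, whose ranks grow with the graph, into layerings whose order
depends only on their height.

\begin{theorem}\label{thm-separable}
Let $\GG$ be a hereditary class. If $\GG$ has strongly sublinear cuts, then there is a function $k(h)=h^{O(1)}$ such that all graphs in $\GG$ are $(h,k(h))$-separable for all $h\ge2$.
If $\rho_\GG(n)=O(n/\log^{30}n)$, then the same holds with $k(h)=2^{O(\sqrt h)}$.
\end{theorem}

The second half assembles such layerings into a merge sequence. It minimizes a potential that counts, by a dimension in a tensor product, the pairs that are not separated yet.
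The VC-dimension of a graph is recalled in Section~\ref{sec-aux}.

\begin{theorem}\label{thm-engine}
For every $d\ge1$ there exists $c\ge1$ with the following property. Let $k_1,k_2,\ldots$ and $\theta_1\le\theta_2\le\ldots$ be positive integers such that
\begin{equation}\label{eq-theta}
\theta_i^{3/2}\ge c\,(2^ik_i)^7\,\theta_{i+1}\qquad\text{for all $i\ge1$.}
\end{equation}
If $G$ has VC-dimension at most $d$ and is $(2^{i+2},k_i)$-separable for all $i\ge 1$, then $G$ has a merge sequence whose radius-$r$ width is at most
$(\theta_i+2)^{d(d+1)}$ whenever $5r+2\le 2^i$.
\end{theorem}

Sections~\ref{sec-link} and~\ref{sec-game} prepare the proof of Theorem~\ref{thm-separable}, which is given in Section~\ref{sec-separable}.
Theorem~\ref{thm-engine} is proved in Sections~\ref{sec-control} and~\ref{sec-engine}. The converse implications and the proofs of the main results are in Section~\ref{sec-main}.

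\section{Auxiliary results}\label{sec-aux}

Throughout, $G$ is a graph with vertex set $V$ and adjacency matrix $M$, and logarithms are binary. The neighborhood of $v$ is denoted by $N(v)$.
For $Z\subseteq V$, we write $u\equiv_Z v$ if $N(u)\cap Z=N(v)\cap Z$.

A set system \emph{shatters} a set $A$ if every subset of $A$ is the intersection of $A$ with a member of the system.
Its \emph{VC-dimension} is the largest size of a shattered set. The VC-dimension of $G$ is that of $\{N(v):v\in V\}$. We use three classical results.

\begin{lemma}[Sauer~\cite{sauer}, Shelah~\cite{shelah}]\label{lemma-sauer}
The members of a set system of VC-dimension at most $d$ have at most $(m+1)^d$ distinct intersections with any set of size $m$.
\end{lemma}

\begin{lemma}[Haussler and Welzl~\cite{hw}]\label{lemma-net}
Consider a system of subsets of $V$ of VC-dimension at most $d$, and let $0<\eta\le1/2$. If some probability distribution on $V$ gives each member measure at least $\eta$, then some set of
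$O_d(\eta^{-1}\log\eta^{-1})$ elements intersects all members.
\end{lemma}

\begin{lemma}[Edmonds~\cite{edmonds}]\label{lemma-edmonds}
For two matroids on $V$ with rank functions $r_1$ and $r_2$, the largest size of a common independent set is $\min_{A\subseteq V}\,(r_1(V\setminus A)+r_2(A))$.
\end{lemma}

Let $w_\GG(n)$ be the largest rank-width of a graph in $\GG$ with at most $n$ vertices; we allow $n$ to be a real number. The following facts are standard.

\begin{lemma}\label{lemma-rw}
If $G$ has rank-width at most $k$ and $T\subseteq V$ has size at least $2$, then some cut of rank at most $k$ has at most $2|T|/3$ vertices of $T$ on each side.
If $\GG$ is hereditary, then
$$\rho_\GG(n)\le w_\GG(n)\le\sum_{t\ge0}\rho_\GG(\lfloor(2/3)^tn\rfloor).$$
\end{lemma}
\begin{proof}
Descend from the root of an optimal decomposition, always to a son containing at least half of the vertices of $T$ in the current node.
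The first node with at most $2|T|/3$ vertices of $T$ has more than $|T|/3$ of them. This proves the first claim and the lower bound on $w_\GG$.

For the upper bound, form a decomposition by splitting each node $X$ along a balanced cut of $G[X]$ of minimum rank. The complement of a node $X$ is the union of the siblings of the nodes on the path from $X$ to the root.
Hence $\rk(X,V\setminus X)$ is at most the sum of the ranks of the cuts used along this path.
\end{proof}

In particular, for a hereditary class and $0<\delta<1$, each of the bounds $O(n^\delta)$ and $O(n/\log^{30}n)$ holds for $\rho_\GG$ if and only if it holds for $w_\GG$.

\begin{lemma}\label{lemma-vc}
Every hereditary class $\GG$ with sublinear cuts has bounded VC-dimension.
\end{lemma}
\begin{proof}
Let $s$ be large and let $m=3s$. A random $s\times s$ matrix over $\FF$ has rank at most $s/2$ with probability at most $2^s2^{-s^2/4}$, since then
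$\lceil s/2\rceil$ of its rows lie in the span of the others. By the union bound, there is an $m\times m$ matrix $H$ all of whose $s\times s$ submatrices have rank greater than $s/2$.

Suppose that the neighborhoods of some $G\in\GG$ shatter a set of size $2m$, and let $A$ consist of $m$ of its vertices. Every subset of $A$ equals $N(v)\cap A$ for at least $2^m\ge2m$ vertices $v$.
Thus there is a set $B$ disjoint from $A$ with $M[A,B]=H$. Let $(X,X')$ be a balanced cut of $G[A\cup B]$. Exchanging its sides if necessary, we have $|X\cap A|\ge|X\cap B|$.
Since $2s\le|X|\le4s$, it follows that $|X\cap A|\ge s$ and $|X'\cap B|\ge s$. Hence $\rho_\GG(6s)>s/2$, which is false for large $s$.
\end{proof}

\section{Layerings and linkages}\label{sec-link}

We need a version of Menger's theorem for ranks and short paths: either a small induced subgraph certifies that two sets are well connected, or a layering of small order separates them.
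The min--max formula in the proof is the flow theorem for linking systems, see Schrijver~\cite{schrijver} and Goemans, Iwata and Zenklusen~\cite{giz}. We include its short derivation.

\begin{lemma}\label{lemma-menger}
Let $T_0,T_1\subseteq V$ be disjoint and let $h,k\ge1$ be integers. At least one of the following holds.
\begin{itemize}
\item[\rm(i)] There is a set $Y\subseteq V$ of size at most $h^2k$ such that $\rk(A,B)\ge k$ for every partition of $Y\cup T_0\cup T_1$ into sets $A\supseteq T_0$ and $B\supseteq T_1$.
\item[\rm(ii)] There is a layering of height $h$ and order less than $hk$ which equals $0$ on $T_0$, and equals $h$ on all but fewer than $hk$ vertices of $T_1$.
\end{itemize}
\end{lemma}
\begin{proof}
We work over the field of rational functions over $\FF$ in independent variables $\xi$ and $x_{j,v}$, for $1\le j<h$ and $v\in V$. Let $L$ be obtained from $M$ by putting $\xi$ on the diagonal.
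For all $A,B\subseteq V$, we have
\begin{equation}\label{eq-L}
\rk L[A,B]\ge\rk(A,B)\qquad\text{and}\qquad\rk L[A,B]\ge|A\cap B|.
\end{equation}
The first inequality follows by substituting $\xi=0$, and the second one holds since $\det L[A\cap B,A\cap B]$ is a monic polynomial in $\xi$.

Let $D_j$ be the diagonal matrix with entries $x_{j,v}$. Let $L_1=L$ and $L_{j+1}=L_jD_jL$. For sets $I$ and $J$ of the same size, the Cauchy--Binet formula gives
$$\det L_{j+1}[I,J]=\sum_{C\subseteq V,\ |C|=|I|}\det L_j[I,C]\cdot\det L[C,J]\cdot\prod_{v\in C}x_{j,v}.$$
The variables $x_{j,v}$ appear in neither $L_j$ nor $L$. Hence $L_{j+1}[I,J]$ is nonsingular if and only if both $L_j[I,C]$ and $L[C,J]$ are nonsingular for some $C$.
Thus, for $B\subseteq V$, the rank of $L_{j+1}[T_0,B]$ is the largest size of a set that indexes both independent columns of $L_j[T_0,V]$ and independent rows of $L[V,B]$. By Lemma~\ref{lemma-edmonds},
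$$\rk L_{j+1}[T_0,B]=\min_{A\subseteq V}\bigl(\rk L_j[T_0,V\setminus A]+\rk L[A,B]\bigr).$$
By induction, there are sets $A_0=T_0$, $A_1,\ldots,A_{h-1}$, $A_h=V\setminus T_1$ such that
\begin{equation}\label{eq-mincut}
\rk L_h[T_0,T_1]=\sum_{j=1}^h\rk L[A_{j-1},V\setminus A_j].
\end{equation}

Suppose first that this rank is at least $hk$. Then there are sets $I_0\subseteq T_0$, $I_1,\ldots,I_{h-1}$ and $I_h\subseteq T_1$ of size $hk$ such that all the matrices $L[I_{j-1},I_j]$ are nonsingular.
Let $Y=I_1\cup\ldots\cup I_{h-1}$ and consider a partition as in (i). The rows of $L[I_{j-1},I_j]$ indexed by $A\cap I_{j-1}$ are independent. After deleting the columns indexed by $A\cap I_j$ from these rows,
we are left with a submatrix of $L[A,B]=M[A,B]$. Therefore
$$\rk(A,B)\ge|A\cap I_{j-1}|-|A\cap I_j|.$$
Summing over $j$ gives $h\rk(A,B)\ge hk$, and (i) holds.

Suppose now that the rank in (\ref{eq-mincut}) is less than $hk$. Let $p(v)$ be the least $j<h$ with $v\in A_j$, and let $p(v)=h$ if there is none.
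For $0<i<h$, the set $\{p<i\}$ is $A_0\cup\ldots\cup A_{i-1}$, and $\{p>i\}$ is disjoint from $A_1,\ldots,A_i$. Hence
$$\rk(\{p<i\},\{p>i\})\le\sum_{j=1}^i\rk(A_{j-1},V\setminus A_j)<hk$$
by (\ref{eq-L}). A vertex $v\in T_1$ with $p(v)<h$ belongs to $A_{j-1}\setminus A_j$ for some $j$, as $v\notin A_h$. By (\ref{eq-L}) again, there are fewer than $hk$ such vertices, and (ii) holds.
\end{proof}

\section{A cut-matching game}\label{sec-game}

A set $T$ has exponentially many balanced partitions, and so we cannot afford a separate set $Y$ from Lemma~\ref{lemma-menger} for each of them.
For ordinary paths, this is resolved by the cut-matching game of Khandekar, Rao and Vazirani~\cite{krv}. Our certificates do not define matchings, and we need a version
for arbitrary connectivity functions. The use of entropy is inspired by Khandekar et al.~\cite{kkov}; a different extension of the game, aimed at submodular hypergraphs, appears in~\cite{cot}.

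A \emph{connectivity function} on a finite set $T$ is a non-negative function $f$ on its subsets such that $f(\emptyset)=0$, $f(A)=f(T\setminus A)$, and $f(A\cap B)+f(A\cup B)\le f(A)+f(B)$.
The rank of a cut is a connectivity function on $V$, see~\cite{os}. Complementing $B$ gives $f(A\setminus B)+f(B\setminus A)\le f(A)+f(B)$. Consequently, each of
$f(A\cup B)$, $f(A\cap B)$ and $f(A\triangle B)$ is at most $f(A)+f(B)$. We call $A\subseteq T$ \emph{balanced} if $|T|/3\le|A|\le2|T|/3$.

\begin{lemma}\label{lemma-game}
Let $|T|=K\ge2$ and $k>0$. Suppose that for each balanced $A\subseteq T$ we are given a connectivity function $g_A$ on $T$ such that $g_A(A)\ge k$, and $g_A(B)\le|B|$ for all $B\subseteq T$.
Then there are balanced sets $A_1,\ldots,A_t$ with $t\le(2K\log K)/k$ such that
$$g_{A_1}(A)+\ldots+g_{A_t}(A)>k/8$$
for every balanced set $A$.
\end{lemma}
\begin{proof}
For a partition $\Pi$ of $T$, let $e(\Pi)=\sum_{P\in\Pi}|P|\log|P|$. Let $f(\Pi)$ denote the expected value of $f$ on the union of a uniformly random set of parts of $\Pi$.
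For a connectivity function $f$, let
$$\Gamma(f)=\min_\Pi\,\bigl(e(\Pi)+2f(\Pi)\bigr).$$
The partition $\{T\}$ shows that $0\le\Gamma(f)\le K\log K$. We claim that
\begin{itemize}
\item[($\star$)] \emph{if $A$ is balanced and $f(A)\le k/8$, then $\Gamma(f+g_A)\ge\Gamma(f)+k/2$.}
\end{itemize}
The lemma follows by starting from $f=0$ and applying ($\star$) as long as possible.

Let $g=g_A$ and let $\Pi$ attain the minimum in $\Gamma(f+g)$. Let $\Pi'$ be the common refinement of $\Pi$ and $\{A,T\setminus A\}$, and let $m=\sum_{P\in\Pi}\min(|P\cap A|,|P\setminus A|)$.
If a part $P$ is divided into sets of sizes $a\ge b>0$, then its contribution to $e$ drops by at least $b\log(|P|/b)\ge b$. Hence
\begin{equation}\label{eq-game1}
e(\Pi)\ge e(\Pi')+m.
\end{equation}

Let $B$ and $B'$ be independent uniformly random unions of parts of $\Pi$. Then $(B\cap A)\cup(B'\setminus A)$ is a uniformly random union of parts of $\Pi'$.
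Thus $f(\Pi')$ is at most the expected value of $f(B\cap A)+f(B'\setminus A)$, which equals that of $f(B\cap A)+f(B\setminus A)$. Since $B\setminus A=(B\cup A)\cap(T\setminus A)$, we have
$$f(B\cap A)+f(B\setminus A)\le f(B\cap A)+f(B\cup A)+f(A)\le f(B)+2f(A),$$
and so
\begin{equation}\label{eq-game2}
f(\Pi)\ge f(\Pi')-2f(A).
\end{equation}

Finally, let $C$ be the union of the parts of $\Pi$ with more than half of their elements in $A$. Then $|A\triangle C|=m$, and thus $k\le g(A)\le g(C)+m$.
As in~\cite{fmv}, observe that $g(C)\le g(B)+g(B\triangle C)$ and that $B\triangle C$ has the same distribution as $B$. Therefore
\begin{equation}\label{eq-game3}
2g(\Pi)\ge k-m.
\end{equation}
By (\ref{eq-game1}), (\ref{eq-game2}) and (\ref{eq-game3}),
$$\Gamma(f+g)=e(\Pi)+2f(\Pi)+2g(\Pi)\ge e(\Pi')+2f(\Pi')+k-4f(A)\ge\Gamma(f)+k/2,$$
which proves ($\star$).
\end{proof}

\section{Layerings and sublinear cuts}\label{sec-separable}

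We first find layerings whose order is a small fraction of the size of the set to be divided.

\begin{lemma}\label{lemma-balanced}
Let $\GG$ be a hereditary class, and let $h\ge2$, $s\ge12$ and $K\ge sh$ be integers such that
\begin{equation}\label{eq-hyp}
w_\GG(3h^2K\log K)\le\frac{K}{64s^2h^2\log K}.
\end{equation}
For every $G\in\GG$ and every set $T$ of $K$ vertices, there is a layering of height $h$ and order at most $K/s$ with at least $K/4$ vertices of $T$ in each end.
\end{lemma}
\begin{proof}
Let $k=\lfloor K/(sh)\rfloor\ge K/(2sh)$. For each balanced $A\subseteq T$, apply Lemma~\ref{lemma-menger} to $A$ and $T\setminus A$. If (ii) holds for some $A$, then we are done, since $hk\le K/s$ and $K/3-K/s\ge K/4$.

Otherwise, let $Y_A$ be the set from (i) and let $X_A=T\cup Y_A$. For $B\subseteq T$, let
$$g_A(B)=\min\{\rk(C,X_A\setminus C):C\subseteq X_A,\ C\cap T=B\}.$$
Taking unions and intersections of minimizers shows that $g_A$ is submodular, and thus it is a connectivity function on $T$. We have $g_A(A)\ge k$ by (i), and $g_A(B)\le\rk(B,X_A\setminus B)\le|B|$.
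Let $A_1,\ldots,A_t$ be given by Lemma~\ref{lemma-game}, so that $t\le(2K\log K)/k\le4sh\log K$. The set $X=X_{A_1}\cup\ldots\cup X_{A_t}$ satisfies
$$|X|\le K+th^2k\le3h^2K\log K.$$
By Lemma~\ref{lemma-rw}, the graph $G[X]\in\GG$ has a cut $(C,X\setminus C)$ of rank at most $w_\GG(|X|)$ such that $C\cap T$ is a balanced subset of $T$.
Restricting this cut to $X_{A_j}$ shows that $g_{A_j}(C\cap T)\le w_\GG(|X|)$ for every $j$. Using (\ref{eq-hyp}), we get
$$\frac k8<t\cdot w_\GG(|X|)\le\frac{K}{16sh}\le\frac k8,$$
a contradiction.
\end{proof}

Next, we make the order independent of $|T|$. The argument is modeled on the proof that a smallest hitting set of a bramble is well linked, see~\cite{reed}.
If an optimal layering had large order, we could split a basis of one of its large matrices and obtain a better layering.

\begin{lemma}\label{lemma-reduce}
Let $h\ge2$, $s=(32h)^5$ and $k_0\ge s$. Suppose that for every $I\subseteq V$ with $|I|\ge k_0$, there is a layering of height $3h$ and order at most $|I|/s$ with at least $|I|/4$ vertices of $I$ in each end.
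Then $G$ is $(h,k_0)$-separable.
\end{lemma}
\begin{proof}
Let $T$ be a set of $K>k_0$ vertices. For a layering $p$ of height $h$, let $m(p)$ be the smaller of the numbers of vertices of $T$ in its two ends, and let
$$c(p)=1+\sum_{j=1}^{h-1}\rk(\{p<j\},\{p>j\}),\qquad\mu(p)=\frac{m(p)}{c(p)^{1/4}}.$$
Choose $p$ with $\mu(p)$ maximum. The layering equal to $h$ on $\lfloor K/2\rfloor$ vertices of $T$ and to $0$ elsewhere has $m\ge K/3$ and $c\le hK$. Hence
$$m(p)^2\ge\mu(p)^2\ge\frac{K^{3/2}}{9\sqrt h}\ge\frac{K^{3/2}}{k_0}.$$
It remains to show that the order $k$ of $p$ is at most $k_0$.

Suppose that $k>k_0$, and note that $k<c(p)\le hk$. Choose $i$ such that the matrix $M[\{p<i\},\{p>i\}]$ has rank $k$, and let $I$ index a basis of its rows.
Let $q$ be the layering of height $3h$ and order at most $k/s$ given by the assumption for $I$. Let $\varepsilon=1/(32h)$.

Assume first that both $\{q\le h\}$ and $\{q\ge2h\}$ contain at least $\varepsilon m(p)$ vertices of $T$. Then $q'=\min(h,\max(0,q-h))$ is a layering of height $h$ with $m(q')\ge\varepsilon m(p)$ and
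$$c(q')\le1+(h-1)k/s\le hk/s<hc(p)/s.$$
Since $\varepsilon(s/h)^{1/4}>1$, we have $\mu(q')>\mu(p)$, a contradiction.

Hence, replacing $q$ by $3h-q$ if necessary, $\{q\le h\}$ contains fewer than $\varepsilon m(p)$ vertices of $T$. The layering $p'=\min(p,q)$ of height $h$ then satisfies $m(p')>(1-\varepsilon)m(p)$.
For $0<j<h$, we have $\{p'<j\}=\{p<j\}\cup\{q<j\}$ and $\{p'>j\}=\{p>j\}\cap\{q>j\}$, and so
$$\rk(\{p'<j\},\{p'>j\})\le\rk(\{p<j\},\{p'>j\})+k/s.$$
The first term on the right is at most $\rk(\{p<j\},\{p>j\})$. For $j=i$ we can do better. The set $I_0=I\cap q^{-1}(0)$ has size at least $k/4$ and is contained in $\{q<i\}$, and thus
$$\rk(\{p<i\},\{p'>i\})=\rk(I,\{p'>i\})\le|I\setminus I_0|+\rk(I_0,\{q>i\})\le3k/4+k/s.$$
Altogether,
$$c(p')\le c(p)-k/4+hk/s\le c(p)-k/8\le(1-4\varepsilon)c(p)\le(1-\varepsilon)^4c(p).$$
Therefore $\mu(p')>\mu(p)$, which is again a contradiction.
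\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-separable}]
Let $h\ge2$ and $s=(32h)^5$. By Lemma~\ref{lemma-reduce}, it suffices to find $k(h)\ge3sh$ such that Lemma~\ref{lemma-balanced} applies with height $3h$ to all $K\ge k(h)$.
Let $n=27h^2K\log K\ge K$. For height $3h$, the condition (\ref{eq-hyp}) reads
$$\frac{w_\GG(n)}{n}\le\frac{\gamma}{h^{14}\log^2K}$$
for an absolute constant $\gamma>0$. If $\GG$ has strongly sublinear cuts, then by Lemma~\ref{lemma-rw} the left side is $O(K^{\delta-1})$ for some $\delta<1$, and we can take $k(h)=h^{O(1)}$.
If $\rho_\GG(n)=O(n/\log^{30}n)$, then the left side is $O(1/\log^{30}K)$. The condition then holds once $\log^{28}K$ exceeds a constant multiple of $h^{14}$, and we can take $k(h)=2^{O(\sqrt h)}$.
\end{proof}

\section{Controlled layerings}\label{sec-control}

From now on, we identify subsets of $V$ with vectors of $\FF^V$ and vertices with singletons. Thus $\FF^S$ is the space of subsets of $S$, and addition is the symmetric difference.
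For $\alpha\subseteq V$, let $N(\alpha)=\sum_{v\in\alpha}N(v)$ be the set of vertices with an odd number of neighbors in $\alpha$.

Given a layering $p$, a pair $(u,v)$ of vertices is \emph{far} if $|p(u)-p(v)|\ge2$. A set $Z\subseteq V$ \emph{controls} $p$ if
\begin{itemize}
\item[(C1)] for every $v\in V$ there is $\alpha_v\subseteq Z$ such that $|p(u)-p(v)|\le1$ for all $u\in N(v+\alpha_v)$; and
\item[(C2)] if $(u,v)$ and $(u',v')$ are far, $u\equiv_Zu'$ and $v\equiv_Zv'$, then $M(u,v)=M(u',v')$.
\end{itemize}
Every superset of $Z$ then controls $p$ as well. The following lemma is an analogue of the simulation of arbitrary flips by definable ones~\cite{lcw,sep}.

\begin{lemma}\label{lemma-control}
For every $d$ there is $c_d\ge 1$ such that in a graph of VC-dimension at most $d$, every layering $p$ of height $h\ge2$ and order at most $k$, where $k\ge1$, is controlled by a set of size at most $c_d(hk)^3$.
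\end{lemma}
\begin{proof}
For each $i$, the matrix with rows $p^{-1}(i)$ and columns $\{p<i-1\}\cup\{p>i+1\}$ has rank at most $2k$. Taking a basis of its rows for every $i$, we obtain a set of at most $2k(h+1)$ vertices that satisfies (C1).

A \emph{conflict} is a quadruple $(u,v,u',v')$ such that $(u,v)$ and $(u',v')$ are far and $M(u,v)\ne M(u',v')$. Its \emph{witness set} is $(N(u)\triangle N(u'))\cup(N(v)\triangle N(v'))$.
To ensure (C2), it suffices to intersect all witness sets. They have at most $(m+1)^{4d}$ distinct intersections with any set of size $m$ by Lemma~\ref{lemma-sauer}, and so their VC-dimension is bounded in terms of $d$.
Let $m=4k+2$ and $\eta=1/(16h^2m)$. We claim that
\begin{itemize}
\item[($\star$)] \emph{for every probability distribution on the conflicts, some vertex lies in the witness set with probability at least $\eta$.}
\end{itemize}
Given ($\star$), the minimax theorem yields a distribution on $V$ in which every witness set has measure at least $\eta$, and Lemma~\ref{lemma-net} finishes the proof.

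Suppose that ($\star$) fails. The far pairs are covered by fewer than $2h$ rectangles of the form $\{p<i\}\times\{p>i\}$ or $\{p>i\}\times\{p<i\}$, and $M$ has rank at most $k$ on each of them.
Thus there are two such rectangles $Q$ and $Q'$ for which the event that $(u,v)\in Q$ and $(u',v')\in Q'$ has probability at least $1/(4h^2)$. Conditioned on this event, each vertex lies in the witness set with probability less than $1/(4m)$.

Take $m$ independent samples $(u_a,v_a,u'_a,v'_a)$ from the conditional distribution, with witness sets $W_a$. The $m\times m$ matrix with entries
$$H_{ab}=M(u_a,v_b)+M(u'_a,v'_b)$$
has rank at most $2k$, and it has ones on the diagonal. If $H_{ab}=1$, then $M(u_a,v_b)\ne M(u'_a,v_b)$ or $M(u'_a,v_b)\ne M(u'_a,v'_b)$, and so $v_b\in W_a$ or $u'_a\in W_b$.
For $a\ne b$, this happens with probability less than $1/(2m)$ by independence. Hence for some outcome, $H$ has fewer than $m/2$ ones off the diagonal.
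Deleting one index for each of them leaves an identity matrix of size greater than $m/2>2k$, a contradiction.
\end{proof}

For a finite set $\LL$ of layerings, let $d_\LL(u,v)=\max_{p\in\LL}|p(u)-p(v)|$, with $d_\emptyset=0$. This is a pseudometric on $V$.
Combining separations by taking the maximum of distances is an idea from~\cite{flipper,sep}, and the next lemma is a variant of the metric conversion of~\cite{sep}.

\begin{lemma}\label{lemma-homog}
Suppose that $S$ controls all layerings in $\LL$, and that $Y$ intersects every class of $\equiv_S$. If $u\equiv_{S\cup Y}u'$, $v\equiv_{S\cup Y}v'$, $d_\LL(u,v)>5$ and $d_\LL(u',v')>5$, then $M(u,v)=M(u',v')$.
\end{lemma}
\begin{proof}
Suppose that $M(u,v)=0$ and $M(u',v')=1$. Choose $p,p'\in\LL$ with $|p(u)-p(v)|>5$ and $|p'(u')-p'(v')|>5$. Let $C$ and $D$ be the classes of $\equiv_S$ containing $u$ and $v$, and choose $y\in C\cap Y$ and $z\in D\cap Y$.
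Color a pair in $C\times D$ red if its entry in $M$ is $1$, and blue otherwise. By (C2), the values of $p$ on a red pair differ by at most $1$, and so do the values of $p'$ on a blue pair.
For a contradiction, it suffices to find a red walk from $u$ to $v$ or a blue walk from $u'$ to $v'$ of length at most $5$.

The pairs $(u,z)$ and $(u',z)$ have the same color, and so do $(y,v)$ and $(y,v')$.
\begin{itemize}
\item If both colors are red, then $u,z,u',v',y,v$ is a red walk.
\item If both are blue, then $u',z,u,v,y,v'$ is a blue walk.
\item If the first is red and the second is blue, then depending on the color of $(u',v)$, either $u,z,u',v$ is red or $u',v,y,v'$ is blue.
\item If the first is blue and the second is red, then depending on the color of $(u,v')$, either $u,v',y,v$ is red or $u',z,u,v'$ is blue.\qedhere
\end{itemize}
\end{proof}

\section{Layerings and merge-width}\label{sec-engine}

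Our partitions will be given by neighborhoods in nested sets of vertices, as in the definable merge-width of Drabik et al.~\cite{variants}.
In a sparse graph, a natural way to choose such a set $S$ would be to keep the number of close pairs of vertices of $S$ small. We now define a linear-algebraic substitute for this number.

For a layering $p$ and $A,B\subseteq V$, let $d_p(A,B)$ be the minimum of $|p(a)-p(b)|$ over $a\in A$ and $b\in B$, or $\infty$ if $A$ or $B$ is empty.
For $S\subseteq V$, a finite set $\LL$ of layerings, $x\in V$ and $i\ge1$, let
\begin{align*}
U_i(x,S,\LL)&=\operatorname{span}\{\beta\in\FF^S: d_p(x,N(\beta))\ge2^i\text{ for some }p\in\LL\},\\
\Lambda_i(S,\LL)&=\operatorname{span}\{\alpha\otimes\beta:\alpha,\beta\in\FF^S,\ d_p(N(\alpha),N(\beta))\ge2^i-1\text{ for some }p\in\LL\}.
\end{align*}
Let $\kappa_i(x,S,\LL)$ be the codimension of $U_i(x,S,\LL)$ in $\FF^S$, and let $\Phi_i(S,\LL)$ be the codimension of $\Lambda_i(S,\LL)$ in $\FF^S\otimes\FF^S$.
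One may think of $\kappa_i$ as the number of elements of $S$ close to $x$, and of $\Phi_i$ as the number of close pairs. Clearly, enlarging $\LL$ does not increase $\Phi_i$.

The next two lemmas show that the cost of enlarging $S$ is linear in $\kappa_i$, while the gain from a well-chosen layering is superlinear.

\begin{lemma}\label{lemma-cost}
Suppose that $S$ controls all layerings in $\LL$ and that $\kappa_i(x,S,\LL)\le K$ for all $x\in V$. Then for every $Z\subseteq V$ and every finite $\LL'\supseteq\LL$,
$$\Phi_i(S\cup Z,\LL')\le\Phi_i(S,\LL')+2K|Z|+|Z|^2.$$
\end{lemma}
\begin{proof}
We can assume that $Z\cap S=\emptyset$. Let $\Lambda=\Lambda_i(S\cup Z,\LL')$. The space $\FF^{S\cup Z}\otimes\FF^{S\cup Z}$ is the sum of $\FF^S\otimes\FF^S$, of $\FF^Z\otimes\FF^Z$, and of the spaces
$v\otimes\FF^S$ and $\FF^S\otimes v$ for $v\in Z$. Modulo $\Lambda$, the first summand has dimension at most $\Phi_i(S,\LL')$, and the second one has dimension at most $|Z|^2$.

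Let $v\in Z$, and let $\beta\in\FF^S$ and $p\in\LL$ satisfy $d_p(v,N(\beta))\ge2^i$. By (C1), there is $\alpha_v\in\FF^S$ such that $d_p(N(v+\alpha_v),N(\beta))\ge2^i-1$.
Then $(v+\alpha_v)\otimes\beta\in\Lambda$, and so $v\otimes\beta\in\Lambda+\FF^S\otimes\FF^S$. By linearity, the last claim holds for all $\beta\in U_i(v,S,\LL)$.
Hence $v\otimes\FF^S$ has dimension at most $K$ modulo $\Lambda+\FF^S\otimes\FF^S$, and by symmetry so does $\FF^S\otimes v$.
\end{proof}

\begin{lemma}\label{lemma-gain}
Let $T\subseteq S$ be a set whose vertices are linearly independent modulo $U=U_i(x,S,\LL)$. Let $p$ be a layering of height $2^{i+2}$ controlled by a set $Z\subseteq V$, and let $T_0$ and $T_1$ be the intersections of $T$ with the ends of $p$. Then
$$\Phi_{i+1}(S,\LL\cup\{p\})\le\Phi_{i+1}(S,\LL)-|T_0||T_1|+|Z||T|.$$
\end{lemma}
\begin{proof}
Let $\pi:\FF^S\to\FF^S/U$ be the quotient map. Suppose that $\alpha,\beta\in\FF^S\setminus U$ and $q\in\LL$. Both $d_q(x,N(\alpha))$ and $d_q(x,N(\beta))$ are at most $2^i-1$, and thus $d_q(N(\alpha),N(\beta))\le2^{i+1}-2$.
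Hence each generator of $\Lambda_{i+1}(S,\LL)$ has a factor in $U$, and $\pi\otimes\pi$ vanishes on $\Lambda_{i+1}(S,\LL)$.

Fix vectors $\alpha_v\in\FF^Z$ as in (C1) for $p$. For $j\in\{0,1\}$, let $W_j$ be the space of all $\beta\subseteq T_j$ with $\sum_{v\in\beta}\alpha_v=0$. Then $\dim W_j\ge|T_j|-|Z|$.
For $\beta\in W_j$ we have $N(\beta)=\sum_{v\in\beta}N(v+\alpha_v)$, and so on $N(\beta)$, the value of $p$ differs by at most $1$ from its value on $T_j$.
Since $2^{i+2}-2\ge2^{i+1}-1$, it follows that $W_0\otimes W_1\subseteq\Lambda_{i+1}(S,\LL\cup\{p\})$.

The map $\pi$ is injective on $\FF^T$, and thus $\pi\otimes\pi$ is injective on $W_0\otimes W_1$. Therefore, $W_0\otimes W_1$ intersects $\Lambda_{i+1}(S,\LL)$ trivially.
Its dimension is at least $|T_0||T_1|-|Z|(|T_0|+|T_1|)$, and the claim follows.
\end{proof}

A \emph{hierarchy} is a finite set of triples $(p,Z,\ell)$, where $p$ is a layering controlled by $Z$, and $\ell$ is a positive integer called the \emph{level} of the triple.
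For $j\ge1$, let $\LL_j$ be the set of the layerings and $S_j$ the union of the sets $Z$ in the triples of level at least $j$. Let $S_0=V$.
Then $S_0\supseteq S_1\supseteq\ldots$ and $\LL_1\supseteq\LL_2\supseteq\ldots$, and $S_j$ controls all layerings of level at least $j$.

\begin{lemma}\label{lemma-hier}
Under the assumptions of Theorem~\ref{thm-engine} with $c=2^{18}c_d^2$, there is a hierarchy such that $\kappa_i(x,S_j,\LL_{j+1})\le\theta_i$ for all $x\in V$, $j\ge0$ and $i\ge1$.
\end{lemma}
\begin{proof}
Let $z_i=c_d(2^{i+2}k_i)^3$. Then (\ref{eq-theta}) says that
\begin{equation}\label{eq-theta2}
\theta_i^{3/2}\ge2^{i+6}k_iz_i^2\,\theta_{i+1}.
\end{equation}
As $\theta_{i+1}\ge\theta_i$, this implies $\theta_i^{1/2}\ge2k_iz_i$. In particular, we can fix $m$ with $\theta_m\ge|V|$, and the claim is trivial for $i\ge m$. Choose a hierarchy that minimizes
$$\Psi=\sum_{j\ge0}\sum_{i=1}^m\frac{2^{j-i}}{\theta_i}\,\Phi_i(S_j,\LL_{j+1}).$$
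The sum is finite, since $S_j=\emptyset$ for large $j$. The minimum exists, since $2^m\theta_1\cdots\theta_m\Psi$ is a non-negative integer.

Let $\lambda$ be the maximum of $\kappa_i(x,S_j,\LL_{j+1})/\theta_i$ over $x\in V$, $j\ge0$ and $1\le i\le m$, and fix $x$, $j$ and $i$ that attain it. Suppose for a contradiction that $\lambda>1$. Then $i<m$.
Let $T\subseteq S_j$ be a set of vertices that form a basis of $\FF^{S_j}$ modulo $U_i(x,S_j,\LL_{j+1})$, and let $K=|T|=\lambda\theta_i>k_i$.
By separability, there is a layering $p$ of height $2^{i+2}$ and order at most $k_i$ whose ends intersect $T$ in sets $T_0$ and $T_1$ with $|T_0||T_1|\ge K^{3/2}/k_i$.
By Lemma~\ref{lemma-control}, it is controlled by a set $Z$ of size at most $z_i$.

Add the triple $(p,Z,j+1)$ to the hierarchy. This adds $p$ to $\LL_{\ell+1}$ for $\ell\le j$, and it adds $Z$ to $S_\ell$ for $\ell\le j+1$. We perform the two changes in this order.

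The first change increases no term of $\Psi$. By Lemma~\ref{lemma-gain}, it decreases $\Phi_{i+1}(S_j,\LL_{j+1})$ by at least
$$\frac{K^{3/2}}{k_i}-z_iK\ge\frac{K^{3/2}}{2k_i}\ge\frac{\lambda\theta_i^{3/2}}{2k_i}.$$
By (\ref{eq-theta2}), it therefore decreases $\Psi$ by at least
$$\frac{2^{j-i-1}}{\theta_{i+1}}\cdot\frac{\lambda\theta_i^{3/2}}{2k_i}\ge16\cdot2^j\lambda z_i^2.$$

For the second change, consider any $\ell\le j+1$ and $a\le m$. Apply Lemma~\ref{lemma-cost} with $S=S_\ell$, with the original set $\LL_{\ell+1}$ as $\LL$, and with the new one as $\LL'$.
By the choice of $\lambda$, the corresponding value of $\Phi_a$ grows by at most $2\lambda\theta_az_i+z_i^2\le3\lambda\theta_az_i^2$. Hence $\Psi$ grows by at most
$$\sum_{\ell=0}^{j+1}\sum_{a=1}^m2^{\ell-a}\cdot3\lambda z_i^2\le12\cdot2^j\lambda z_i^2.$$
In total $\Psi$ has decreased, which contradicts the choice of the hierarchy.
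\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-engine}]
Take the hierarchy from Lemma~\ref{lemma-hier}, and let $J\ge0$ be such that all its levels are at most $J$. Fix a linear ordering of $V$.
For $0\le j\le J+1$, let $Y_j$ consist of the smallest vertex of each class of $\equiv_{S_j}$, and let $\PP_j$ be the partition into the classes of $\equiv_{S_j\cup Y_j}$.
Since $S_{j+1}\subseteq S_j$, we have $Y_{j+1}\subseteq Y_j$, and so $\PP_j$ refines $\PP_{j+1}$.
Let $R_0=\emptyset$, and for $j\ge1$ let $R_j$ consist of the pairs $uv$ with $d_{\LL_j}(u,v)\le5$. These sets increase with $j$, and $R_{J+1}$ contains all pairs.

Consider the sequence that starts with the partition into singletons and the empty set, continues with $(\PP_0,R_0),\ldots,(\PP_{J+1},R_{J+1})$, and ends with $(\{V\},R_{J+1})$.
This is a merge sequence. Indeed, the parts of $\PP_0$ consist of vertices with equal neighborhoods, and for $j\ge1$ the required condition is Lemma~\ref{lemma-homog}.
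The first step has width $1$. The last step has width at most $2$, since $S_{J+1}=\emptyset$ and $|Y_{J+1}|=1$.

Let $0\le j\le J$, $x\in V$ and $5r+2\le2^i$. The ball of radius $r$ around $x$ in $(V,R_{j+1})$ is contained in $B=\{u:d_{\LL_{j+1}}(x,u)\le5r\}$. We bound the number of parts of $\PP_j$ that meet $B$.
Let $B^+=\{u:d_{\LL_{j+1}}(x,u)\le5r+1\}$.

For each generator $\beta$ of $U_i(x,S_j,\LL_{j+1})$, the set $N(\beta)$ is disjoint from $B^+$. Thus the linear map $\beta\mapsto N(\beta)\cap B^+$ vanishes on this subspace of $\FF^{S_j}$, and $\rk(B^+,S_j)\le\theta_i$.
The rows of $M[B^+,S_j]$ are determined by their entries in a basis of the columns. By Lemma~\ref{lemma-sauer}, it follows that $B^+$ meets at most $b=(\theta_i+1)^d$ classes of $\equiv_{S_j}$. In particular, $|Y_j\cap B^+|\le b$.

If $y\in Y_j\setminus B^+$, then some $p\in\LL_{j+1}$ has $|p(x)-p(y)|\ge5r+2$, and so the pair $(u,y)$ is far in $p$ for every $u\in B$.
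By (C2), the entry $M(u,y)$ for $u\in B$ depends only on the class of $u$ in $\equiv_{S_j}$. Hence the part of $\PP_j$ containing a vertex $u\in B$ is determined by this class and by $N(u)\cap Y_j\cap B^+$.
By Lemma~\ref{lemma-sauer}, the number of parts that meet $B$ is at most $b(b+1)^d\le(\theta_i+2)^{d(d+1)}$.
\end{proof}

\section{Sublinear cuts and merge-width}\label{sec-main}

The remaining implication is a dense form of the ball-growing argument of Plotkin, Rao and Smith~\cite{prs}.

\begin{lemma}\label{lemma-converse}
Let $G$ be a graph with $n\ge3$ vertices, let $\ell\ge1$ be an integer, and let $r=\ell\lceil\log n\rceil$. Then $G$ has a balanced cut of rank at most $2n/\ell+\mw_{2r}(G)$.
\end{lemma}
\begin{proof}
Let $(\PP_1,R_1),\ldots,(\PP_m,R_m)$ be a merge sequence of radius-$2r$ width $w=\mw_{2r}(G)$. We can assume that $R_1=\emptyset$. By appending a step of width $1$, we can also assume that $R_m$ contains all pairs.
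Let $t\ge2$ be the least index such that some ball of radius $r$ in $(V,R_t)$ has more than $n/3$ vertices. Let $B_a$ denote the ball of radius $a$ in $(V,R_t)$ with the same center.
Choose $a$ with $r\le a<2r$ such that the set $F=B_{a+1}\setminus B_a$ has size at most $n/r$. Let $H$ be the subgraph of $(V,R_{t-1})$ induced by $B_a$.

Start with $A=D=\emptyset$ and repeat the following while $|A|<n/3$. Choose a vertex of $B_a\setminus A$, and let $C_i$ be the ball of radius $i$ around it in $H-A$. By the choice of $t$, we have $|C_r|\le n/3$.
Since $(1+1/\ell)^r\ge n$, there is $i<r$ with $|C_{i+1}|\le(1+1/\ell)|C_i|$. Add $C_{i+1}$ to $A$, and add $C_{i+1}\setminus C_i$ to $D$.

At the end, $n/3\le|A|\le2n/3$ and $|D|\le n/\ell$. No pair in $R_{t-1}$ joins $A\setminus D$ to $B_a\setminus A$ by the construction, and none joins $A$ to $V\setminus B_{a+1}$, as $R_{t-1}\subseteq R_t$.
Hence in the matrix $M[A\setminus D,V\setminus(A\cup F)]$, the rows indexed by vertices from the same part of $\PP_{t-1}$ are equal. Since $A\subseteq B_{2r}$ meets at most $w$ parts, we conclude that
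$\rk(A,V\setminus A)\le w+|D|+|F|\le w+2n/\ell$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The claims (a) and (b) are equivalent by Lemma~\ref{lemma-rw}, and (e) clearly implies (d). If $\mw_r(\GG)=O(r^b)$, then Lemma~\ref{lemma-converse} with $\ell=\lceil n^{1/(b+1)}\rceil$ gives
$\rho_\GG(n)=O(n^{b/(b+1)}\log^bn)$. Thus (d) implies (a).

Suppose that (a) holds. By Lemma~\ref{lemma-vc}, the graphs in $\GG$ have VC-dimension at most some $d\ge1$.
By Theorem~\ref{thm-separable}, there is an integer $a\ge1$ such that they are $(2^{i+2},k_i)$-separable with $k_i=a2^{ai}$ for all $i\ge1$.
Let $b=14(a+1)$ and $\theta_i=\gamma2^{bi}$. Then
$$\theta_i^{3/2}/\theta_{i+1}=\gamma^{1/2}2^{-b}2^{7(a+1)i},$$
and so (\ref{eq-theta}) holds if the integer $\gamma$ is large enough. For $r\ge1$, the least $i$ with $2^i\ge5r+2$ satisfies $2^i\le14r$.
Hence the merge sequence from Theorem~\ref{thm-engine} has radius-$r$ width at most $(\gamma(14r)^b+2)^{d(d+1)}$ for all $r\ge1$, and (e) holds.

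It remains to deal with (c). It implies (b), since rank-width is at most clique-width~\cite{os}. Conversely, suppose that (b) and thus also (d) hold, and let $w=\mw_2(\GG)$.
Bonamy and Geniet~\cite{bg} proved that in a graph with $\mw_2\le w$, the vertices outside any non-empty set $Z$ have at most $w2^{w+2}|Z|$ distinct neighborhoods in $Z$.
Let $X$ be a node of an optimal decomposition of an $n$-vertex graph in $\GG$. Taking for $Z$ a basis of the columns of $M[X,V\setminus X]$, we see that the vertices of $X$ have $O(n^\delta)$ distinct neighborhoods outside $X$.
If this number is at most $m$ for every node of a decomposition, then the clique-width is at most $2m$, see Rao~\cite{rao}. Thus (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-subexp}]
Suppose that $\rho_\GG(n)=O(n/\log^{30}n)$. By Lemma~\ref{lemma-vc} and Theorem~\ref{thm-separable}, the graphs in $\GG$ have bounded VC-dimension and are $(2^{i+2},k_i)$-separable with $\log k_i=O(2^{i/2})$.
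Let $\theta_i=\lceil2^{\gamma2^{i/2}}\rceil$. Then
$$\log\bigl(\theta_i^{3/2}/\theta_{i+1}\bigr)\ge\gamma\,(3/2-\sqrt2)\,2^{i/2}-1,$$
and since $3/2>\sqrt2$, the condition (\ref{eq-theta}) holds for large $\gamma$. Theorem~\ref{thm-engine} now gives $\mw_r(\GG)=2^{O(\sqrt r)}$.

Conversely, suppose that $\mw_r(\GG)=2^{o(r)}$. For every fixed $\ell$, Lemma~\ref{lemma-converse} gives $\rho_\GG(n)\le2n/\ell+n^{o(1)}$, and thus $\rho_\GG(n)=o(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sparse}]
A class with polynomial expansion has bounded average degree in all subgraphs, and so it excludes a biclique. By Theorem~\ref{thm-dn}, it has strongly sublinear separators.
Distributing the vertices of a balanced separator of size $s$ between the two parts, always to the smaller one, gives a balanced cut of rank at most $s$. Hence Theorem~\ref{thm-main} applies.

Conversely, by Theorem~\ref{thm-main}, the $n$-vertex graphs of a hereditary class with polynomial merge-width have clique-width $O(n^\delta)$ for some $\delta<1$.
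Gurski and Wanke~\cite{gw} proved that a graph of clique-width $k$ with no $K_{t,t}$ subgraph has treewidth less than $3kt$.
Thus, if the class excludes a biclique, then the subgraphs of its members have strongly sublinear separators, and the class has polynomial expansion by Theorem~\ref{thm-dn}.
\end{proof}

\end{document}
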